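\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title[The congruence subgroup property away from $p$]{On the congruence subgroup property away from $p$ for complex hyperbolic lattices}
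\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arithmetic lattices in $\SU(n,1)$ have rank one, so Serre's conjecture predicts that their congruence kernels are infinite. We show that many of them nevertheless have the {\it congruence subgroup property away from $p$}: every finite quotient of order prime to $p$, solvable or not, is a congruence quotient. For lattices of the second type defined by a quaternion algebra ramified above $p$, with $n\geq 7$, this holds for all congruence subgroups, and so the congruence kernel has no nontrivial quotient of order prime to $p$. For lattices of the first type, whose congruence kernel is known to be infinite, it holds for $n\geq 4$ whenever the lattice is special at a suitable ramified place above $p$. The proofs use the $p$-adic geometry of ball quotients to reduce the problem to $S$-arithmetic groups of higher rank.
\end{abstract}

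\maketitle

\section{Introduction}\label{S:Intro}

The purpose of this paper is to obtain positive results on the Congruence Subgroup Problem (CSP) for lattices in the rank one group $\SU(n,1)$. The classical congruence subgroup property is not expected to hold for these lattices. We will see that it often does hold once we disregard the finite quotients whose order is divisible by one particular prime.

To be precise, let $G$ be an absolutely almost simple simply connected algebraic group over a number field $K$, and let $S$ be a set of places containing the set $V^K_\infty$ of archimedean ones. The {\it congruence kernel} $C^S(G)$ is the kernel of the natural map $\widehat{G}^S\to\overline{G}^S$ between the completions of $G(K)$ in the $S$-arithmetic and the $S$-congruence topologies. Suppose that $S$ is finite and that $G$ is isotropic at its nonarchimedean places. Serre \cite{Se} conjectured that $C^S(G)$ is finite if $\mathrm{rk}_S\,G=\sum_{v\in S}\mathrm{rk}_{K_v}G$ is at least two, and infinite if $\mathrm{rk}_S\,G=1$. The first half is known for many groups (cf. \cite{R1}), and results covering all types are available when $S$ is infinite and large. Prasad and Rapinchuk \cite{PR2} proved that $C^S(G)=1$ if $S$ almost contains a suitable generalized arithmetic progression. Using almost strong approximation in tori, Rapinchuk and Tralle \cite{RT} extended this to tractable sets, and Rapinchuk \cite{R2} to suitable sets of positive density. Here we consider the other extreme, where $S=V^K_\infty$ and $\mathrm{rk}_S\,G=1$. We then write $C(G)$ for $C^S(G)$.

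\begin{definition}
Let $p$ be a prime. A congruence subgroup $\Gamma\subset G(K)$ has the {\it congruence subgroup property away from $p$} if the kernel of every homomorphism from $\Gamma$ to a finite group of order prime to $p$ is a congruence subgroup.
\end{definition}

From now on, $K$ is totally real, $E$ is a totally imaginary quadratic extension of $K$, and $\Delta$ is a central division $E$-algebra with a positive involution of the second kind. We let $G=\SU(V,h)$, where $h$ is a nondegenerate hermitian form on a $\Delta$-module $V$, and we assume that
\begin{equation}\label{E:sign}
G(K\otimes_\QQ\RR)\simeq \SU(n,1)\times \SU(n+1)^{[K:\QQ]-1},\qquad n\geq 2.
\end{equation}
Up to commensurability, all arithmetic lattices in $\SU(n,1)$ arise from such groups. One says that $G$ is of the {\it first type} if $\Delta=E$, and of the {\it second type} otherwise. Our main result for the second type descends from $V^K_\infty\cup\{v\}$ to $V^K_\infty$.

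\begin{thm}\label{T:A}
Let $v$ be a place of $K$ above $p$ such that $G$ is $K_v$-isomorphic to $\mathrm{SL}_s(D)$, where $s\geq 2$ and $D$ is a central division $K_v$-algebra of degree $d\geq 2$. Assume that $C^{S}(G)=1$ for $S=V^K_\infty\cup\{v\}$. Then $C(G)$ has no nontrivial finite quotient of order prime to $p$. Thus, every congruence subgroup of $G(K)$ has the congruence subgroup property away from $p$.
\end{thm}

Here $\mathrm{rk}_S\,G=s\geq 2$, so the assumption is predicted by the higher rank half of Serre's conjecture. It is a theorem when $\Delta$ is a quaternion algebra and $\dim_\Delta V\geq 4$ (see Theorem \ref{T:known}). This gives the following unconditional statement.

\begin{cor}\label{C:A}
Suppose that $\Delta$ is a quaternion algebra and $n\geq 7$. If $\Delta$ ramifies at some place above $p$, then $C(G)$ has no nontrivial finite quotient of order prime to $p$.
\end{cor}

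Nothing of this kind can be true for all congruence subgroups of a group of the first type. Indeed, by Kazhdan \cite{Ka} and Shimura \cite{Sh} some of them map onto $\ZZ$. It turns out, however, that a condition on the level at a single place restores the property. Let $p$ be odd, and let $v$ be a place of $K$ above $p$ such that
\begin{equation}\label{E:v}
K_v=\QQ_p,\quad v \text{ ramifies in } E,\quad\text{and all other places of $K$ above $p$ split in $E$}.
\end{equation}
For $K=\QQ$, this simply means that $p$ ramifies in $E$. We fix a uniformizer $\pi\in E_v$ with $\bar\pi=-\pi$.

\begin{definition}\label{D:special}
Let $\Delta=E$. A lattice $\Lambda_v\subset V\otimes_KK_v$ with $h$-dual $\Lambda_v^\vee$ is {\it special} if it contains $\pi\Lambda_v^\vee$ with index $1$ or $p$. A subgroup $\Gamma\subset G(K)$ is {\it special at $v$} if $\Gamma=G(K)\cap(P_v\times U)$, where $P_v\subset G(K_v)$ is the stabilizer of a special lattice and $U\subset G(\AF_f^v)$ is an arbitrary compact open subgroup.
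\end{definition}

Special lattices are also known as $\pi$-modular and almost $\pi$-modular lattices. They always exist if $n$ is even, and for $n$ odd they exist if and only if $h$ is hyperbolic over $K_v$ (cf. \cite{Ja}).

\begin{thm}\label{T:B}
Let $G$ be of the first type with $n\geq 4$, and let $v$ be a place above an odd prime $p$ that satisfies \eqref{E:v}. Then every subgroup $\Gamma\subset G(K)$ which is special at $v$ has the congruence subgroup property away from $p$.
\end{thm}

The theorem covers both cocompact lattices and Picard modular groups. The group of permutations of fewer than $p$ letters has order prime to $p$, and a finite nilpotent group is the product of its Sylow subgroups. So we obtain the following.

\begin{cor}
In the situation of Theorem \ref{T:B}, every subgroup of $\Gamma$ of index less than $p$ is a congruence subgroup. If $\Gamma$ is special at two such places with different residue characteristics, then all its finite nilpotent quotients are congruence quotients.
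\end{cor}

We should stress that these results do not decide whether $C(G)$ is finite for groups of the second type, since our method says nothing about quotients of order divisible by $p$. In Theorem \ref{T:B} such quotients have to be excluded, as $C(G)$ is infinite there.

The closest earlier results that we know of are the following. For certain lattices of the second type, the first Betti number of every congruence subgroup vanishes by work of Rapoport--Zink, Rogawski and Clozel (see \cite{Cl}), and Klingler \cite{Kl} proved the rigidity of their representations of small dimension. Boston and Ellenberg \cite{BE}, following Calegari and Dunfield \cite{CD}, showed that the pro-$3$ completion of one arithmetic Kleinian group is a congruence completion. In contrast, Theorems \ref{T:A} and \ref{T:B} control arbitrary finite quotients of order prime to $p$.

The two proofs are independent. For Theorem \ref{T:A}, we use Scholze's Hodge--Tate period map \cite{Sc} to show that a small $p$-adic domain in the ball quotient detects all finite covers. On this domain, a unipotent element of $G(K_v)$ can be joined to the identity through a family of polydiscs, and therefore it acts trivially on torsors of order prime to $p$. The family comes from Serre--Tate theory \cite{Kz}; similar actions on Igusa varieties appear in \cite{CS} and \cite{Ho}. For Theorem \ref{T:B}, we use the fact that the ball quotient has good reduction at $v$. We show that its supersingular locus carries the whole fundamental group of the integral model, and that this locus is the quotient of a simply connected scheme by an $S$-arithmetic group of higher rank. The connection between supersingular points, fundamental groups and the CSP goes back to Ihara \cite{Ih}.

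The paper is organized in the following way. In \S\ref{S:examples} we give examples and introduce the relevant moduli spaces. Theorem \ref{T:A} is proved in \S\S\ref{S:Lefschetz}--\ref{S:unipotent}. In \S\ref{S:charp} we carry out the computations in characteristic $p$ that are needed for Theorem \ref{T:B}, whose proof is completed in \S\ref{S:B}.

\vskip3pt

\textbf{Notations and conventions.} We set $m=n+1$. The ring of finite adeles of $K$ is denoted by $\AF_f$, and $\AF_f^v$ is obtained by omitting its $v$-component. Quotients of profinite groups are understood to be continuous. For schemes, $\pi_1$ is the \'etale fundamental group. Analytic spaces are taken in the sense of Berkovich \cite{Be}. Given the place $v$, we fix an isomorphism $\CC\simeq\CC_p$ under which the noncompact real place in \eqref{E:sign} induces $v$.

\section{Complex hyperbolic lattices: examples and moduli spaces}\label{S:examples}

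We first show that the assumptions of our theorems are easy to meet.

\begin{example}
Let $K=\QQ$, and let $E$ be an imaginary quadratic field in which $p$ splits. Take $\Delta=D_0\otimes_\QQ E$, where $D_0$ is a definite quaternion $\QQ$-algebra ramified at $p$. Let $h=\langle 1,\ldots,1,b\rangle$ on $V=\Delta^r$, where $b$ is a symmetric element of negative reduced norm. Then $G(\RR)=\SU(2r-1,1)$, and Corollary \ref{C:A} applies if $r\geq 4$.
\end{example}

\begin{example}
Let $p$ be odd, $E=\QQ(\sqrt{-p})$ and $h=\langle 1,\ldots,1,-1\rangle$, with $n\geq 4$ even. Then Theorem \ref{T:B} applies to a Picard modular group in this commensurability class, and to all its congruence subgroups of level prime to $p$. To get cocompact examples for every $n\geq 4$, take a real quadratic field $K$ in which $p$ splits, and choose $E$ so that \eqref{E:v} holds. By weak approximation there is $a\in K^\times$ such that $h=\langle 1,\ldots,1,a\rangle$ satisfies \eqref{E:sign} and has maximal Witt index over $K_v$.
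\end{example}

The only input on the CSP in higher rank that we need is the following known result.

\begin{thm}\label{T:known}
Let $G'=\SU(V',h')$, where $h'$ is a nondegenerate hermitian form, of any signature, in at least four variables over $E$ or over a quaternion division $E$-algebra with an involution of the second kind. Let $S=V^K_\infty\cup\{v\}$ for a finite place $v$. If $\mathrm{rk}_S\,G'\geq 2$, then $C^S(G')=1$.
\end{thm}

Indeed, $C^S(G')$ is central by the theorems of Rapinchuk and Tomanov (see \cite{R1}, \cite{To}). The group $G'$ is isotropic at all finite places, so the Margulis--Platonov conjecture says that $G'(K)$ has no proper noncentral normal subgroups; see \cite[Ch. 9]{PlR} for forms over $E$ and \cite{OA} for the general case. It follows that $C^S(G')$ is dual to the metaplectic kernel $M(S,G')$, which is trivial by \cite[Main Theorem]{PR1}.

We now return to the group $G$. Choose $\delta\in E^\times$ with $\bar\delta=-\delta$, and consider the alternating form $\psi=\mathrm{Tr}_{E/\QQ}(\delta\cdot\mathrm{Trd}\,h)$ on $V$. Let $\mc{O}_\Delta\supset\mc{O}_E$ be an order stable under the involution, and let $\Lambda\subset V$ be an $\mc{O}_\Delta$-lattice on which $\psi$ is integral. The $\Delta$-linear complex structures on $V\otimes_\QQ\RR$ that are polarized by $\psi$ form a complex $n$-ball $\BB$. Each of them makes $(V\otimes_\QQ\RR)/\Lambda$ into a polarized abelian variety $A$ with an action of $\mc{O}_\Delta$. For an embedding $\tau\colon E\to\CC$, the $\tau$-part of $\Lie\,A$ is a sum of $r_\tau$ copies of the simple $\Delta\otimes_\tau\CC$-module. We have $\{r_\tau,r_{\bar\tau}\}=\{1,n\}$ above the noncompact place, and $\{r_\tau,r_{\bar\tau}\}=\{0,m\}$ above the others. Changing the sign of $\delta$ at a real place interchanges $r_\tau$ and $r_{\bar\tau}$, so by weak approximation each of these pairs can be ordered as we like.

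Let $\Gamma(N)\subset G(K)$ be the group of elements that preserve $\Lambda$ and act trivially on $\Lambda/N\Lambda$. For $N\geq 3$, the same conditions define the same subgroup of the full unitary group, because the reduced norm of such an element is a root of unity congruent to $1$ modulo $N$. Hence
$$X(N)=\Gamma(N)\backslash\BB$$
is a connected component of the fine moduli space of polarized abelian varieties with an $\mc{O}_\Delta$-action and a level $N$ structure. It is a smooth variety with topological fundamental group $\Gamma(N)$, and it is projective unless $\Delta=E$ and $K=\QQ$.

\section{Proof of Theorem \ref{T:A}: a Lefschetz property}\label{S:Lefschetz}

In this section and the next one, $v$ is as in Theorem \ref{T:A}. Then $\Delta\neq E$, and $v$ splits in $E$ into two places $w$ and $\bar w$. The $\Delta_w$-module $V_w$ is a sum of $s$ simple modules, and $G(K_v)$ is the group of its automorphisms of reduced norm one. We write $V_w=V_1\oplus V_2$ with $V_1$ simple.

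We choose $\delta$ so that $r_\tau=0$ for all the embeddings $\tau$ inducing $w$, except for a single one, $\tau_0$, which has $r_{\tau_0}=1$. We take $\mc{O}_\Delta$ maximal at $w$, and $\Lambda$ such that $\Lambda_w=\Lambda_1\oplus\Lambda_2$ with $\Lambda_i\subset V_i$, while $\Lambda_{\bar w}$ is the $\psi$-dual of $\Lambda_w$. Fix a sufficiently divisible integer $N\geq 3$ prime to $p$, and let $X_j$ $(j\geq 1)$ be the $\CC_p$-analytic space associated with $X(Np^j)$. Let $A$ be the universal abelian variety, and put $\mc{G}=A[w^\infty]$. Over $X_j$ we have an identification $\mc{G}[p^j]=\Lambda_w/p^j\Lambda_w$.

Every geometric fiber of $A$ has good reduction. Otherwise, the torus in its Raynaud extension would contribute to $\Lie\,A$ a nonzero free $\Delta\otimes_\QQ\CC_p$-module, contradicting $r_{\tau_0}=1$. So $X_j$ has a normal formal model over which $A$ extends to an abelian scheme. At a geometric point, the connected part $\mc{G}^0$ of $\mc{G}$ is nontrivial and stable under $\mc{O}_\Delta$, hence its height is at least $\dim_{\QQ_p}V_1$. Equality holds precisely on the generic fiber of an open formal subscheme, and there $\mc{G}^0[p^j]$ is a locally constant subgroup of $\Lambda_w/p^j\Lambda_w$. Consequently,
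$$O_j=\{x\in X_j\mid \mc{G}^0_x[p^j]=\Lambda_1/p^j\Lambda_1\}$$
is a compact analytic domain in $X_j$. Our aim in this section is the following.

\begin{prop}\label{P:Lef}
If a finite \'etale cover of $X_j$ has a section over $O_j$, then its pullback to $X_{j'}$ has a section for some $j'\geq j$.
\end{prop}

We begin with a connectedness statement.

\begin{lemma}\label{L:conn}
Let $Y$ be a connected smooth projective variety of dimension $n$ over $\CC_p$, and let $\mc{A}\subset Y^{\rm an}$ be a union of at most $n-1$ affinoid domains. Then $Y^{\rm an}\setminus\mc{A}$ is nonempty and connected.
\end{lemma}

\begin{proof}
We use \'etale cohomology with coefficients in $\FF_\ell$, $\ell\neq p$. An $n$-dimensional affinoid has no cohomology in degrees $>n$ (see \cite[Theorem 7.3]{BM}). Since intersections of affinoid domains are affinoid, the Mayer--Vietoris sequence gives $H^i(\mc{A})=0$ for $i>2n-2$. Therefore $H^{2n}_c(Y^{\rm an}\setminus\mc{A})\simeq H^{2n}(Y^{\rm an})$ is one-dimensional, and the claim follows from Poincar\'e duality \cite[\S 7.3]{Be}.
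\end{proof}

Let $X_\infty$ be the inverse limit of the compact topological spaces $X_j$, and let $\mc{F}$ be the analytic variety of Lagrangian subspaces of $V\otimes_\QQ\CC_p$. The subspaces transversal to a given Lagrangian defined over $\QQ_p$ form a {\it big cell}. It is an affine space whose complement is a divisor. By a {\it standard polydisc} we mean a translate, under $\mathrm{GSp}(V\otimes_\QQ\QQ_p)$, of the closed unit polydisc in the big cell attached to a symplectic $\QQ_p$-basis. Every compact subset of a big cell lies in the interior of a standard polydisc.

We will use \cite[Theorem 3.3.18]{Sc}, pulled back along the finite maps from the $X_j$ to Siegel modular varieties. It provides a continuous map $\pi_{\rm HT}\colon X_\infty\to\mc{F}$ with the following two properties.

\vskip1mm

(a) A point with values in a complete algebraically closed field $\Omega$ is sent to the Hodge--Tate subspace $\Lie\,A\subset T_pA\otimes_{\ZZ_p}\Omega=V\otimes_\QQ\Omega$.

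(b) The preimage of a standard polydisc is also the preimage of an affinoid domain in $X_j$, for all large $j$.

\vskip1mm

By our choice of $\delta$, the Hodge--Tate subspace is determined by its $\tau_0$-part, which is a simple $\Delta\otimes_{\tau_0}\Omega$-submodule of $V_w\otimes_{\tau_0}\Omega$. Such submodules form a projective space $\PP\subset\mc{F}$ of dimension $n$, so $\pi_{\rm HT}$ takes values in $\PP$. Those contained in $V_i\otimes_{\tau_0}\Omega$ form a linear subspace $\PP_i$. The subspaces $\PP_1$ and $\PP_2$ are complementary, and
\begin{equation}\label{E:dim}
\dim\PP_2=n-d\leq n-2.
\end{equation}

\begin{lemma}\label{L:cover}
For every open neighborhood $W$ of $\PP_1$ in $\PP$, there are $n-1$ standard polydiscs that cover $\PP\setminus W$.
\end{lemma}

\begin{proof}
The Lagrangians defined over $\QQ_p$ are Zariski-dense, so any finite set of points of $\mc{F}$ lies in a big cell. By induction on $e$, a closed subvariety of dimension $e$ is covered by $e+1$ big cells. In view of \eqref{E:dim} and the compactness of $\PP_2$, the interiors of some $n-1$ standard polydiscs cover $\PP_2$. The rest of $\PP$ is a compact set $R$ disjoint from $\PP_2$. Let $z\in G(K_v)$ act by $p^{1-s}$ on $V_1$ and by $p$ on $V_2$. Then $z^kR\subset W$ for large $k$, and the $z^k$-translates of our polydiscs are as required.
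\end{proof}

\noindent{\it Proof of Proposition \ref{P:Lef}.} First, we observe that $\pi_{\rm HT}^{-1}(\PP_1)$ maps into $O_j$. By \cite[Theorem B]{SW}, the functor that sends a $p$-divisible group over $\mc{O}_\Omega$ to its Tate module with the Hodge--Tate subspace is fully faithful. So at a point of $\pi_{\rm HT}^{-1}(\PP_1)$, the projection $\Lambda_w\to\Lambda_2$ comes from a homomorphism of $\mc{G}$ to the \'etale group $\Lambda_2\otimes\QQ_p/\ZZ_p$. This gives $T_p\mc{G}^0\subset\Lambda_1$, and equality holds because $V_1$ is simple.

Now let $Y\to X_j$ be a finite \'etale cover with a section over $O_j$. As $O_j$ is compact, the section extends to an open neighborhood $W_j$ of $O_j$ (cf. \cite[\S 4.3]{Be}). As $X_\infty$ is compact, there is an open neighborhood $W$ of $\PP_1$ such that $\pi_{\rm HT}^{-1}(W)$ maps into $W_j$. Apply Lemma \ref{L:cover} and (b). For some $j'\geq j$, we obtain a union $\mc{A}\subset X_{j'}$ of $n-1$ affinoid domains such that $X^\circ=X_{j'}\setminus\mc{A}$ maps into $W_j$.

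By Lemma \ref{L:conn}, $X^\circ$ is nonempty and connected. So our section over $X^\circ$ lands in one connected component $Y'$ of $Y\times_{X_j}X_{j'}$. The same lemma, applied to $Y'$, shows that the preimage of $X^\circ$ in $Y'$ is connected. A connected cover with a section has degree one, hence $Y'\to X_{j'}$ is an isomorphism. \hfill$\Box$

\section{Proof of Theorem \ref{T:A}: the action of unipotent elements}\label{S:unipotent}

Fix a nonzero $\nu\in\Hom_{\mc{O}_\Delta}(\Lambda_2,\Lambda_1)$, which exists since $s\geq 2$, and let $u=1+\nu\in G(K_v)$. We regard $u$ as an element of $G(\AF_f)$. By strong approximation, it is congruent modulo $Np^j$ to an element $\gamma\in\Gamma(N)$. So it acts on $X_j$, by changing the level structure, and it preserves $O_j$. Throughout this section, $Q$ is a finite group of order prime to $p$.

\begin{lemma}\label{L:disc}
Let $O$ be a compact $\CC_p$-analytic space and $\mathbb{D}$ a closed polydisc. Then pullback is an equivalence between the categories of \'etale $Q$-torsors on $O$ and on $O\times\mathbb{D}$.
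\end{lemma}

\begin{proof}
By induction, we may assume that $\mathbb{D}$ is a disc. Over a complete algebraically closed field, a disc is connected and all $Q$-torsors on it are trivial \cite[\S 6.3]{Be}. Since $\mathbb{D}$ is compact, a trivialization over a geometric fiber spreads out over an \'etale neighborhood in $O$. So, \'etale locally on $O$, a torsor on $O\times\mathbb{D}$ is isomorphic to the pullback of its restriction to $O\times\{0\}$. The fibers being connected, there is only one such isomorphism which is the identity over $O\times\{0\}$, and therefore the local isomorphisms glue. Full faithfulness also follows from connectedness.
\end{proof}

\begin{prop}\label{P:homotopy}
For every $Q$-torsor $Y$ on $X_j$, the torsors $Y$ and $u^*Y$ are isomorphic over $O_j$.
\end{prop}

\begin{proof}
Cover $O_j$ by the generic fibers $O$ of small affine open subsets $\mathrm{Spf}\,R$ of the formal model. Over $R$ we have the connected-\'etale sequence
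\begin{equation}\label{E:ce}
0\to\mc{G}^0\to\mc{G}\to T\otimes\QQ_p/\ZZ_p\to 0,
\end{equation}
where $T$ is a lisse sheaf of projective $\mc{O}_{\Delta,w}$-modules with $T/p^jT=\Lambda_2/p^j\Lambda_2$. Then $\mc{H}=\mc{H}om_{\mc{O}_\Delta}(T,\mc{G}^0)$ is a formal Lie group, and we may assume that $\mc{H}=\mathrm{Spf}\,R[[x_1,\ldots,x_e]]$.

Let $t\colon T\to\mc{G}^0$ be the universal point of $\mc{H}$. Let $\mc{E}_t$ be the pushout of the sequence $0\to T\to T[1/p]\to T\otimes\QQ_p/\ZZ_p\to 0$ along $p^jt$, and let $\mc{G}_t$ be the Baer sum of $\mc{E}_t$ and \eqref{E:ce}. This is a deformation of $\mc{G}$, with its $\mc{O}_\Delta$-action, that depends only on $p^jt$. The formula $y\mapsto(-t(y),p^{-j}y)$ defines a splitting $T/p^jT\to\mc{E}_t[p^j]$, and hence an isomorphism
\begin{equation}\label{E:level}
\mc{G}_t[p^j]\simeq\mc{G}[p^j].
\end{equation}
We deform $A[\bar w^\infty]$ to the dual of $\mc{G}_t$, and leave the other factors of $A[p^\infty]$ constant. By the Serre--Tate theorem \cite[1.2.1]{Kz}, this gives a deformation $A_t$ of $A$ over $R[[x_1,\ldots,x_e]]$, together with its polarization, its $\mc{O}_\Delta$-action and its level $N$ structure. On the generic fiber, \eqref{E:level} and its dual supply a level $p^j$ structure. The generic fiber $\mc{H}_\eta$ of $\mc{H}$ is the product of $O$ and an open polydisc, so its classifying map does not leave our component of the moduli space. We have thus constructed a morphism
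$$a\colon\mc{H}_\eta\to X_j.$$

Along the section $t=0$, the morphism $a$ is the inclusion of $O$. The map $\nu$ defines a section of $\mc{H}[p^j]$, viz. $T/p^jT=\Lambda_2/p^j\Lambda_2\to\Lambda_1/p^j\Lambda_1=\mc{G}^0[p^j]$. For $t=\pm\nu$ we have $p^jt=0$, so that $A_t=A$, while \eqref{E:level} becomes the automorphism $u$ or $u^{-1}$ of $\mc{G}[p^j]$. Thus $a=u$ along one of these two sections. All three sections lie in $O\times\mathbb{D}$ for a closed polydisc $\mathbb{D}$. Applying Lemma \ref{L:disc} to $a^*Y$, we obtain an isomorphism $Y\simeq u^*Y$ over $O$. By the uniqueness in the proof of the lemma, it is independent of $\mathbb{D}$ and of the coordinates. So these isomorphisms glue over $O_j$.
\end{proof}

\noindent{\it Proof of Theorem \ref{T:A}.} Let $C$ be the maximal quotient of $C(G)$ of order prime to $p$, and let
$$1\to C\longrightarrow\widetilde{G}\longrightarrow G(\AF_f)\to 1$$
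be the corresponding quotient of the arithmetic completion of $G(K)$. We must show that $C=1$.

First, we claim that a lift $\hat u$ of $u$ acts on $C$ by an inner automorphism. Let $\chi\colon C(G)\to Q$ be a surjection. As $C(G)$ is the intersection of the profinite completions of the congruence subgroups, $\chi$ is induced by a homomorphism $\varphi\colon\Gamma(Np^j)\to Q$ for some $N$ and $j$. Let $Y$ be the corresponding torsor on $X_j$. Propositions \ref{P:homotopy} and \ref{P:Lef}, the latter applied to the cover $\mathrm{Isom}_Q(Y,u^*Y)$, show that $Y$ and $u^*Y$ become isomorphic over some $X_{j'}$. In other words, $\varphi$ and $\varphi\circ\mathrm{Int}\,\gamma$ are conjugate on $\Gamma(Np^{j'})$ by an element of $Q$. Since $\gamma^{-1}\hat u$ lies in the completion of $\Gamma(Np^j)$, we conclude that $\chi\circ\mathrm{Int}\,\hat u$ is conjugate to $\chi$. This is true for every $\chi$, so the claim follows by compactness.

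The elements of $G(K_v)$ whose lifts act on $C$ by inner automorphisms form a normal subgroup. It contains the noncentral element $u$, hence it is all of $G(K_v)=\mathrm{SL}_s(D)$. Let $H\subset\widetilde{G}$ be the preimage of $G(K_v)$, let $Z$ be the centralizer of $C$ in $H$, and let $Z_1$ be the closure of $[Z,Z]$. These subgroups are normal in $\widetilde{G}$. We have just seen that $Z$ maps onto $G(K_v)$, and then so does $Z_1$.

Thus $\widetilde{G}/Z_1$ is an extension of $G(\AF_f^v)$ by the profinite group $C/(C\cap Z_1)$, in which $G(K)$ is dense. The preimage of a compact open subgroup $U\subset G(\AF_f^v)$ is a profinite group containing the $S$-arithmetic group $G(K)\cap U$ as a dense subgroup. It follows that $C/(C\cap Z_1)$ is a quotient of $C^S(G)=1$. Therefore $H=Z=Z_1$; that is, $C$ is central in $H$, and $H$ is topologically perfect.

A lift of an element of $G(\AF_f^v)$ acts trivially on $H/C$. So it fixes all commutators in $H$, and hence centralizes $H$. We conclude that $C$ is central in $\widetilde{G}$. Finally, $M(V^K_\infty,G)=1$ by \cite[Main Theorem]{PR1}, because the Lie group $\SU(n,1)$ is not simply connected. As $\widetilde{G}$ splits over $G(K)$, this means that every character of $C$ extends to a continuous character of $\widetilde{G}$. The latter is trivial on $H\supset C$, and so $C=1$. \hfill$\Box$

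\section{Some computations in characteristic $p$}\label{S:charp}

For the rest of the paper we work under the assumptions of Theorem \ref{T:B}. We choose $\Lambda$ so that $\Lambda_v$ is the given special lattice and $\Lambda$ is self-dual at the other places above $p$. Above each of these other places we select one place $w$ of $E$. We choose $\delta$ so that $\psi$ and $h$ define the same duality at $p$, and $r_\tau=0$ whenever $\tau$ induces one of the selected places. Fix $N\geq 3$ prime to $p$.

Let $\mc{O}\subset\CC_p$ be the ring of integers in a sufficiently large finite extension of $W(\overline{\FF}_p)[1/p]$. The moduli problem of \S\ref{S:examples} extends over $\mc{O}$ as in \cite[Ch. 6]{RZ}. We let $\mc{X}$ be the schematic closure of $X(N)$ in the resulting scheme, and $\mc{X}_s$ its special fiber. The universal abelian scheme is again called $A$, and $\omega=(\det\Lie\,A)^{-1}$. Let $\mc{V}$ be the $v$-part of the de Rham homology $H_1^{\rm dR}(A)$, and let $\Fil=\ker(\mc{V}\to\Lie\,A)$. On the generic fiber, $\pi$ acts on $\Fil$ with two eigenvalues $\varpi$ and $-\varpi$, labeled so that their multiplicities are $1$ and $n$.

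\subsection{Good reduction.} The smoothness in the next statement is due to Pappas and Rapoport \cite{PaR} for $m$ even, and to Richarz \cite[Proposition 4.16]{Ar} for $m$ odd. We give a direct proof because we need the line bundle $\mc{Q}$.

\begin{prop}\label{P:smooth}
The scheme $\mc{X}$ is smooth over $\mc{O}$. There is a subbundle $\mc{K}\subset(\pi-\varpi)\mc{V}$ of corank one which is contained in $\Fil$, and the quotient $\mc{Q}=(\pi-\varpi)\mc{V}/\mc{K}$ satisfies $\mc{Q}^{-2}\simeq\omega$ on $\mc{X}_s$.
\end{prop}

\begin{proof}
By the theory of local models \cite[Ch. 3]{RZ}, \cite{PaR}, the triple $(\mc{X},\mc{V},\Fil)$ is described \'etale locally as follows. Put $\mc{V}_0=\Lambda_v\otimes_{\ZZ_p}\mc{O}$. Over $\mc{O}[1/p]$, consider all subspaces $\mc{K}\oplus\mc{K}^\perp$, where $\mc{K}$ is a hyperplane in the $(-\varpi)$-eigenspace of $\pi$, and $\mc{K}^\perp$ is its annihilator in the $\varpi$-eigenspace. The local model is the closure of this family in the Grassmannian of $\mc{V}_0$.

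By \cite{Ja}, $\Lambda_v$ has a basis in which $h$ has the matrix $\pi J\oplus(\varepsilon)$. Here $J$ is the standard alternating matrix, $\varepsilon\in\ZZ_p^\times$, and the last basis vector $f$ is present only for $m$ odd. Let $(z:a)$ be the corresponding homogeneous coordinates on $\PP^n_{\mc{O}}$, where $a=0$ if $m$ is even. In the $\mc{O}$-span of the basis, consider the linear form $\xi(y+bf)={}^tzJy+\varepsilon ab$, and set
$$\mc{K}=(\pi-\varpi)\ker\xi,\qquad g=z+\tfrac12(\pi+\varpi)af,\qquad\Fil=\mc{K}+\langle g\rangle.$$
The component of $g$ in the $(-\varpi)$-eigenspace has coordinates $(z,0)\in\ker\xi$. Its component in the $\varpi$-eigenspace has coordinates $(z,\varpi a)$ and spans $\mc{K}^\perp$. So over $\mc{O}[1/p]$ we recover the above family.

Now consider the special fiber. Where $z\neq 0$, we have $g\notin\pi\mc{V}_0$. So $\Fil$ has rank $m$, and it determines $(z:a)$ because $\Fil\cap\pi\mc{V}_0=\mc{K}$. At the single point where $z=0$, we have $g=\frac12\pi af\notin\mc{K}$, so $\Fil=\pi\mc{V}_0$ also has rank $m$. The differential of the map $(z:a)\mapsto\Fil$ at this point is injective, since $g\equiv z \pmod{\pi\mc{V}_0}$. We thus have a morphism from $\PP^n_{\mc{O}}$ to the Grassmannian which is a closed immersion on the special fiber, and hence everywhere. So the local model is $\PP^n_{\mc{O}}$, and $\mc{X}$ is smooth. The locally defined subbundles $\mc{K}$ agree on the generic fiber, so they glue.

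Over $\CC$, let $\mc{V}_\tau$ be the $\tau$-part of $H_1^{\rm dR}(A)$. The line bundle $\det\mc{V}_\tau$ has a regular connection with trivial monodromy, so it is trivial. The nonzero $\tau$-parts of $\Lie\,A$ are $\mc{Q}$, the quotient of one $\mc{V}_\tau$ by $\mc{K}^\perp\simeq\mc{Q}^{-1}$, and some of the remaining $\mc{V}_\tau$. Hence $\omega\otimes\mc{Q}^2$ is trivial on the generic fiber, if $\mc{O}$ is large enough. It is then given by a divisor supported on $\mc{X}_s$. The components of $\mc{X}_s$ are disjoint and their sum is principal, so this bundle is trivial on $\mc{X}_s$.
\end{proof}

\subsection{Hasse invariants.} The next construction is modeled on the height stratification for K3 surfaces \cite{GK}. We set $k=\lfloor m/2\rfloor$.

\begin{prop}\label{P:Hasse}
There are reduced closed subschemes $\mc{X}_s=Z_0\supset Z_1\supset\cdots\supset Z_k$ such that each $Z_i$ is the zero set of a section of a positive power of $\omega$ on $Z_{i-1}$. The group $A[v^\infty]$ has no \'etale part at the points of $Z_1$, and it is supersingular at the points of $Z_k$.
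\end{prop}

\begin{proof}
For a perfect affine scheme over $\mc{X}_s$, let $(M,F,\mathsf{V})$ be the covariant Dieudonn\'e module of $A[v^\infty]$, so that $M/pM=\mc{V}$ and $\mathsf{V}M/pM=\Fil$. Let $M_1$ be the kernel of the surjection
$$\lambda\colon M\to M/\pi M\simeq\pi\mc{V}\to\mc{Q}.$$
The inclusion $\mc{K}\subset\Fil$ means that $\pi M_1\subset\mathsf{V}M$. Since $F\mathsf{V}M=\pi^2M$, we obtain $FM_1\subset\pi M$.

We construct $Z_i$ inductively in such a way that
\begin{equation}\label{E:Fi}
F^iM\subset\pi^{i-1}M_1\quad\text{over } Z_i.
\end{equation}
This holds for $i=0$. If it holds for $i-1$, then over $Z_{i-1}$ we have
$$F^iM\subset\pi^{i-1}M\quad\text{and}\quad F^iM_1\subset\pi F^{i-1}M\subset\pi^{i-1}M_1.$$
So $\lambda\circ\pi^{1-i}F^i$ induces a $p^i$-linear endomorphism of $\mc{Q}$. This is a section of $\mc{Q}^{1-p^i}\simeq\omega^{(p^i-1)/2}$ on the perfection of $Z_{i-1}$, and a power of it is defined on $Z_{i-1}$. Its zero set $Z_i$ satisfies \eqref{E:Fi}.

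Normalize the slopes of $F$ so that $\pi$ has valuation $1$. Then there are $m$ slopes; they lie in $[0,2]$ and are symmetric about $1$. At a point of $Z_i$ we have $F^{i+1}M\subset\pi^iM$, so all slopes are at least $i/(i+1)$. This proves the assertion about $Z_1$. Suppose that at some point exactly $r\geq 1$ slopes are less than $1$. Then $r\leq k$ by symmetry. Their sum is an integer less than $r$, so the smallest one is at most $1-1/r<k/(k+1)$. Such a point cannot lie in $Z_k$.
\end{proof}

\subsection{The Rapoport--Zink space.} Let $\mc{S}$ be a connected component of the reduced Rapoport--Zink space attached to a supersingular fiber of $A[v^\infty]$ and to the above local model. Its structure was determined by Wu \cite[Theorem 1]{Wu}, and again by He, Luo and Shi \cite{HLS}. There is an $m$-dimensional hermitian $E_v$-space $V'$, not hyperbolic if $m$ is even, for which the following holds. Call a lattice $L\subset V'$ a {\it vertex lattice} if $\pi L^\vee\subset L\subset L^\vee$. Then $B_L=L/\pi L^\vee$ is a nondegenerate quadratic space over $\FF_p$, of Witt index $e(L)=\lfloor(\dim B_L-1)/2\rfloor$.

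\vskip1mm

(i) The scheme $\mc{S}$ is stratified by varieties $\mc{S}_L^\circ$ indexed by the vertex lattices. Each $\mc{S}_L^\circ$ is a Deligne--Lusztig variety for a Coxeter element of $\mathrm{SO}(B_L)$, and its closure $\mc{S}_L$ is the union of the $\mc{S}_{L'}^\circ$ with $L'\subset L$.

(ii) The closure $\mc{S}_L$ is a smooth irreducible closed subvariety of dimension $e(L)$ in a component of the variety of maximal isotropic subspaces of $B_L\otimes\overline{\FF}_p$.

(iii) The part of the Rapoport--Zink space where the quasi-isogeny has a given height has at most two connected components.

\begin{prop}\label{P:sc}
The scheme $\mc{S}$ is simply connected.
\end{prop}

\begin{proof}
We use the following remark twice. Let $\mc{L}$ be a set of vertex lattices that is closed under passing to smaller ones. Suppose that the order complex of $\mc{L}$ and all the $\mc{S}_L$ with $L\in\mc{L}$ are simply connected. Then so is the union of these $\mc{S}_L$. Indeed, for a finite \'etale cover $Y$ of the union, $L\mapsto\pi_0(Y|_{\mc{S}_L})$ is a local system on $\mc{L}$, hence is constant. By (i), a constant section glues to an open and closed subscheme of $Y$ of degree one.

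We now show by induction on $e=e(L)$ that $\mc{S}_L$ is simply connected. For $e=0,1,2$, the ambient variety in (ii) is a point, $\PP^1$ and $\PP^3$, respectively. So $\mc{S}_L$ is a point, a line, or a smooth surface in $\PP^3$, and all of these are simply connected \cite[XII]{SGA2}. Let $e\geq 3$. The vertex lattices $L'\subsetneq L$ correspond to the nonzero totally isotropic subspaces $\pi L'^\vee/\pi L^\vee$ of $B_L$. These form a spherical building of dimension $e-1\geq 2$, which is simply connected. By the remark, $\partial\mc{S}_L=\mc{S}_L\setminus\mc{S}_L^\circ$ is simply connected. On the other hand, $\mc{S}_L^\circ$ is affine by \cite[\S 2]{Lu}. A connected finite \'etale cover of $\mc{S}_L$ is a smooth projective variety of dimension $\geq 2$. The preimage of $\partial\mc{S}_L$ in it is the complement of an affine open set, so it is connected \cite[Ch. II, \S 6]{Ha}. Thus the cover has degree one.

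Finally, the order complex of all vertex lattices is the Bruhat--Tits building of $\SU(V')$ (cf. \cite[\S 3]{RTW}), which is contractible. A second application of the remark completes the proof.
\end{proof}

\section{The proof of Theorem \ref{T:B}}\label{S:B}

\subsection{The fundamental group of the integral model.} The groups $A[w^\infty]$ at the selected places $w$ are \'etale, so
$$T=\prod_{\ell\neq p}T_\ell A\times\prod_wT_wA$$
is a lisse sheaf on $\mc{X}$. We will deduce Theorem \ref{T:B} from the following statement, in which there is no restriction on the degree of the covers.

\begin{thm}\label{T:pi1}
The monodromy representation $\pi_1(\mc{X})\to\Aut(T)$ is injective.
\end{thm}

We will use Grothendieck's connectedness theorem \cite[XIII, \S 2]{SGA2} in two forms. First, a hypersurface in a complete local domain of dimension $\geq 3$ has connected punctured spectrum. Second, on an irreducible projective variety of dimension $n$, the common zero set of at most $n-1$ sections of ample line bundles is nonempty and connected.

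We also need the minimal compactification. The scheme $\mc{X}$ is normal and finite over a Siegel moduli scheme. So by \cite[Theorem 3 and \S 5]{MP}, it is open in a normal projective $\mc{O}$-scheme $\mc{X}^*$ to which a power of $\omega$ extends as an ample line bundle. The boundary $\mc{X}^*\setminus\mc{X}$ is finite over $\mc{O}$, and it is empty if $K\neq\QQ$.

\begin{lemma}\label{L:Z}
The preimage of $Z_k$ in any connected finite \'etale cover $\mc{Y}\to\mc{X}$ is nonempty and connected.
\end{lemma}

\begin{proof}
Let $\mc{Y}^*$ be the normalization of $\mc{X}^*$ in $\mc{Y}$. It is connected and proper over the complete ring $\mc{O}$, so its special fiber is connected. The complement of $\mc{Y}_s$ in this fiber is a finite set of points. At each of them, the completed local ring of $\mc{Y}^*$ is a normal domain of dimension $n+1$. By the first form of the connectedness theorem, $\mc{Y}_s$ is connected. Being smooth, it is irreducible.

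Let $Y$ be the normalization of the closure of $\mc{Y}_s$ in $\mc{Y}^*$, and let $Y_i\subset\mc{Y}_s$ be the preimage of $Z_i$. The set $Y_1$ is closed in $Y$. This needs proof only for $K=\QQ$. In that case the abelian varieties over $Z_1$ have $p$-rank zero, so they cannot degenerate, and $Z_1$ is proper. By normality, a power of the section defining $Y_1$ extends across the finite set $Y\setminus\mc{Y}_s$. Its zero set has no isolated points, so it is still $Y_1$. For $i\geq 2$, a power of the section defining $Y_i$ extends from $Y_{i-1}$ to $Y$ by ampleness. Thus $Y_k$ is the common zero set of $k\leq n-1$ sections of ample line bundles on $Y$, and the second form of the connectedness theorem applies.
\end{proof}

\noindent{\it Proof of Theorem \ref{T:pi1}.} By Proposition \ref{P:Hasse}, at a point of $Z_k$ the $p$-divisible group of $A$ is isoclinic at each place of $E$. In other words, $Z_k$ lies in the basic locus of $\mc{X}_s$. By Lemma \ref{L:Z}, it lies in one connected component $B$ of that locus, and $\pi_1(B)\to\pi_1(\mc{X})$ is surjective.

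Let $A_0$ be the abelian variety at a point of $Z_k(\overline{\FF}_p)$. By \cite[6.29]{RZ}, $\mathrm{End}_E(A_0)\otimes\QQ$ is a central simple $E$-algebra of degree $m$ which splits at every place. The Rosati involution on it is positive. So the $E$-linear self-quasi-isogenies of $A_0$ that preserve the polarization up to a rational scalar are the unitary similitudes of a totally definite hermitian form $h'$ in $m$ variables over $E$. Put $G'=\SU(h')$ and $S=V^K_\infty\cup\{v\}$.

We now apply the uniformization theorem \cite[Theorems 6.23 and 6.30]{RZ}. The factors of the Rapoport--Zink space at the places $w$ are discrete, so the theorem gives
$$B\simeq\Theta\backslash\mc{S},$$
where $\Theta$ is the group of those quasi-isogenies that preserve $\mc{S}$, the fiber of $T$ and the level $N$ structure. The group $\Theta$ acts freely, the quotient map is \'etale, and $T|_B$ is the local system attached to the natural action of $\Theta$ on the fiber of $T$.

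The similitude factor of an element of $\Theta$ is a positive rational number which is a unit at every prime, so it equals $1$. The determinant is then a root of unity congruent to $1$ modulo $N$, and hence $\Theta\subset G'(K)$. By (iii), $\Theta$ has index at most two in the group of all elements of $G'(K)$ that preserve the fiber of $T$ and the level structure. So $\Theta$ is $S$-arithmetic. Since $m\geq 5$, the form $h'$ has Witt index at least two over $K_v$, and $C^S(G')=1$ by Theorem \ref{T:known}. This means that the profinite completion $\widehat{\Theta}$ embeds into $\Aut(T)$.

By Proposition \ref{P:sc}, every finite \'etale cover of $B$ comes from a finite $\Theta$-set. We therefore have homomorphisms
$$\widehat{\Theta}\twoheadrightarrow\pi_1(B)\twoheadrightarrow\pi_1(\mc{X})\longrightarrow\Aut(T)$$
whose composite is injective. Hence the last one is injective. \hfill$\Box$

\subsection{Proof of Theorem \ref{T:B}.} Let $\varphi\colon\Gamma\to Q$ be a homomorphism to a finite group of order prime to $p$. For $M\geq 1$, let $\Gamma_M$ be the kernel of the action of $\Gamma(N)$ on $T/MT$. It is a congruence subgroup. Since $\Gamma$ is special at $v$ and $\Gamma(N)\subset P_v$, we have $\Gamma_M\subset\Gamma$ for some $M$. The cover $\Gamma_M\backslash\BB\to X(N)$ is a component of the cover that trivializes $T/MT$. So, after enlarging $\mc{O}$, it extends to a finite \'etale cover $\mc{X}_M\to\mc{X}$.

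Put $\Gamma'=\Gamma_M\cap\ker\varphi$. Then $\Gamma'\backslash\BB\to\Gamma_M\backslash\BB$ is a Galois cover of degree prime to $p$, and we may assume that it is defined and Galois over $\mc{O}[1/p]$. It is tamely ramified along the special fiber of $\mc{X}_M$, which is reduced. By Abhyankar's lemma, it becomes unramified there after one more extension of $\mc{O}$. As $\mc{X}_M$ is smooth over $\mc{O}$, the purity theorem shows that the cover extends to a finite \'etale cover of $\mc{X}_M$ (cf. \cite[X, \S 3]{SGA1}), and hence of $\mc{X}$.

Thus the action of $\Gamma(N)$ on $\Gamma(N)/\Gamma'$ factors through a continuous action of $\pi_1(\mc{X})$. Theorem \ref{T:pi1} holds for the enlarged ring $\mc{O}$ as well, and it implies that this action is trivial on $\Gamma_{M'}$ for some $M'$. So $\ker\varphi\supset\Gamma'\supset\Gamma_{M'}$, and $\ker\varphi$ is a congruence subgroup. \hfill$\Box$

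\begin{remark}
In each of the two proofs, the order of $Q$ enters at exactly one point: in Lemma \ref{L:disc} for Theorem \ref{T:A}, and in Abhyankar's lemma for Theorem \ref{T:B}. Theorem \ref{T:pi1} shows that a noncongruence cover of $X(N)$, of any degree, never extends to an \'etale cover of $\mc{X}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ar} K.~Arzdorf, {\it On local models with special parahoric level structure}, Michigan Math. J. {\bf 58} (2009).

\bibitem{Be} V.~Berkovich, {\it \'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES {\bf 78} (1993).

\bibitem{BM} B.~Bhatt, A.~Mathew, {\it The arc-topology}, Duke Math. J. {\bf 170} (2021).

\bibitem{BE} N.~Boston, J.~Ellenberg, {\it Pro-$p$ groups and towers of rational homology spheres}, Geom. Topol. {\bf 10} (2006).

\bibitem{CD} F.~Calegari, N.~Dunfield, {\it Automorphic forms and rational homology $3$-spheres}, Geom. Topol. {\bf 10} (2006).

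\bibitem{CS} A.~Caraiani, P.~Scholze, {\it On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. {\bf 186} (2017).

\bibitem{Cl} L.~Clozel, {\it On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. {\bf 72} (1993).

\bibitem{GK} G.~van der Geer, T.~Katsura, {\it On a stratification of the moduli of K3 surfaces}, J. Eur. Math. Soc. {\bf 2} (2000).

\bibitem{SGA1} A.~Grothendieck, {\it Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, 1971.

\bibitem{SGA2} A.~Grothendieck, {\it Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux} (SGA 2), North-Holland, 1968.

\bibitem{Ha} R.~Hartshorne, {\it Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, 1970.

\bibitem{HLS} Q.~He, Y.~Luo, Y.~Shi, {\it The basic locus of ramified unitary Shimura varieties of signature $(n-1,1)$ at maximal vertex level}, arXiv:2502.06218.

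\bibitem{Ho} S.~Howe, {\it A unipotent circle action on $p$-adic modular forms}, Trans. Amer. Math. Soc. Ser. B {\bf 7} (2020).

\bibitem{Ih} Y.~Ihara, {\it On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press, 1975.

\bibitem{Ja} R.~Jacobowitz, {\it Hermitian forms over local fields}, Amer. J. Math. {\bf 84} (1962).

\bibitem{Kz} N.~Katz, {\it Serre--Tate local moduli}, in: Surfaces alg\'ebriques, Lecture Notes in Math. 868, 1981.

\bibitem{Ka} D.~Kazhdan, {\it Some applications of the Weil representation}, J. Analyse Math. {\bf 32} (1977).

\bibitem{Kl} B.~Klingler, {\it Symmetric differentials, K\"ahler groups and ball quotients}, Invent. Math. {\bf 192} (2013).

\bibitem{Lu} G.~Lusztig, {\it Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. {\bf 38} (1976).

\bibitem{MP} K.~Madapusi Pera, {\it Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 52} (2019).

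\bibitem{OA} OpenAI, {\it The Margulis--Platonov conjecture over number fields}, preprint, 2026, github.com/openai/math.

\bibitem{PaR} G.~Pappas, M.~Rapoport, {\it Local models in the ramified case III. Unitary groups}, J. Inst. Math. Jussieu {\bf 8} (2009).

\bibitem{PlR} V.P.~Platonov, A.S.~Rapinchuk, {\it Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PR1} G.~Prasad, A.S.~Rapinchuk, {\it Computation of the metaplectic kernel}, Publ. Math. IH\'ES {\bf 84} (1996).

\bibitem{PR2} G.~Prasad, A.S.~Rapinchuk, {\it On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. {\bf 292} (2016).

\bibitem{R1} A.S.~Rapinchuk, {\it The congruence subgroup problem}, Contemp. Math. {\bf 243} (1999).

\bibitem{R2} A.S.~Rapinchuk, {\it The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.

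\bibitem{RT} A.S.~Rapinchuk, W.~Tralle, {\it On almost strong approximation in reductive algebraic groups}, arXiv preprint, 2025.

\bibitem{RTW} M.~Rapoport, U.~Terstiege, S.~Wilson, {\it The supersingular locus of the Shimura variety for $\mathrm{GU}(1,n-1)$ over a ramified prime}, Math. Z. {\bf 276} (2014).

\bibitem{RZ} M.~Rapoport, Th.~Zink, {\it Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.

\bibitem{Sc} P.~Scholze, {\it On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. {\bf 182} (2015).

\bibitem{SW} P.~Scholze, J.~Weinstein, {\it Moduli of $p$-divisible groups}, Camb. J. Math. {\bf 1} (2013).

\bibitem{Se} J.-P.~Serre, {\it Le probl\`eme des groupes de congruence pour $\mathrm{SL}_2$}, Ann. of Math. {\bf 92} (1970).

\bibitem{Sh} G.~Shimura, {\it Automorphic forms and the periods of abelian varieties}, J. Math. Soc. Japan {\bf 31} (1979).

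\bibitem{To} G.~Tomanov, {\it On the congruence-subgroup problem for some anisotropic algebraic groups over number fields}, J. Reine Angew. Math. {\bf 402} (1989).

\bibitem{Wu} H.~Wu, {\it The supersingular locus of unitary Shimura varieties with exotic good reduction}, arXiv:1609.08775.

\end{thebibliography}

\end{document}
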